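# Dimension-free stability of Gaussian hypercontractivity: a remainder term in the Bez–Nakamura–Tsuji theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bez, Nakamura and Tsuji found the best constant in Gaussian hypercontractivity for semi-log-subharmonic and semi-log-concave inputs. We keep their constant and add a remainder: a Rényi-type divergence from the input to the nearest Gaussian extremiser. In the forward inequality, the coefficient of the remainder is explicit and depends neither on the dimension nor on the convexity parameter. One case of the theorem applies to all inputs and gives dimension-free stability for Nelson's and Borell's inequalities. We also prove corresponding results, with numerical constants, for the logarithmic Sobolev and Talagrand inequalities.

## 1. Introduction

### 1.1 Notation

A *density* is a probability density on $\mathbb R^n$. Let $\gamma_\beta$ be the density of $N(0,\beta\,\mathrm{id})$, let $\gamma=\gamma_1$, and write $v^a=v(\cdot-a)$. The Ornstein–Uhlenbeck semigroup is
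$$P_sf(x)=\int f\big(e^{-s}x+\sqrt{1-e^{-2s}}\,y\big)\,d\gamma(y).$$

Call $(p,q)$ a *forward pair* if $1<p<q<\infty$, and a *reverse pair* if $-\infty<q<p<1$ and $pq\ne0$. In both cases put $p'=p/(p-1)$, define $s$ by $e^{2s}=(q-1)/(p-1)$, and set
$$N_{p,q}(v)=\big\|P_s[(v/\gamma)^{1/p}]\big\|_{L^q(\gamma)}\in[0,\infty].$$
For every density, $N_{p,q}\le1$ for forward pairs (Nelson [N]) and $N_{p,q}\ge1$ for reverse pairs (Borell [Bo]). Moreover,
$$N_{p,q}(\gamma_\beta)=\beta^{\frac n{2p'}}\beta_s^{-\frac n{2q'}},\qquad \beta_s:=1+(\beta-1)\frac{q'}{p'},$$
provided $\beta_s>0$. This condition is automatic for forward pairs.

We write $D(\cdot\|\cdot)$ for relative entropy, and
$$H(v)=D(v\|\gamma),\quad I(v)=\int\Big|\nabla\log\frac v\gamma\Big|^2v,\quad h(v)=-\int v\log v,\quad J(v)=\int\frac{|\nabla v|^2}{v}.$$
Here $I=J=\infty$ unless $\sqrt v\in H^1_{\rm loc}$. The log-Sobolev and Talagrand deficits are
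$$\delta(v)=\tfrac12I(v)-H(v)\ge 0,\qquad \delta_{\rm Tal}(v)=H(v)-\tfrac12W_2(v,\gamma)^2\ge 0.$$

We use the following classes, in which the logarithms may take the value $-\infty$.

- For $\beta>1$, $\mathcal K_\beta$ consists of the densities with finite second moment for which $\log(v/\gamma_\beta)$ is subharmonic.
- For $0<\beta<1$, $\mathcal K_\beta$ consists of the densities for which $\log(v/\gamma_\beta)$ is concave.
- $\mathcal K_1$ consists of **all** densities.

### 1.2 Previously known results

The main theorem of Bez, Nakamura and Tsuji [BNT, Theorem 1.3] concerns positive, twice differentiable $v\in\mathcal K_\beta\cap L^2(\gamma_\beta^{-1})$. It states that $N_{p,q}(v)\le N_{p,q}(\gamma_\beta)$ for forward pairs. For reverse pairs it gives the opposite inequality when $pq>0$ and $\beta>1$, or when $pq<0$ and $\beta<1$.

They deduce $\delta(v)\ge\delta(\gamma_\beta)$, and prove $\delta_{\rm Tal}(v)\ge\delta_{\rm Tal}(\gamma_\beta)$ under Hessian bounds. This complements the small-covariance estimates of Eldan–Lehec–Shenfeld [ELS] and Mikulincer [Mi].

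The strongest later results known to me are the following.

- Ammari [A1] proved Gaussian saturation and determined the equality cases for Brascamp–Lieb inequalities under log-convexity or log-concavity constraints, with an application to hypercontractivity.
- Ammari [A2] proved quadratic Hellinger stability for extremisable Brascamp–Lieb data; see also [AF, BC]. This framework includes Nelson's inequality through Young's inequality. The constants depend on the datum, which includes the dimension.
- Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] proved dimension-free $L^2$ stability of the log-Sobolev inequality, with a small constant coming from a perturbative analysis. Dovetta and Serra [DoS] showed that the optimal constant $Q$ satisfies $Q<2\pi\log2$, and record that of [DEFFL] as the only known lower bound.
- Machado and Ramos [MaR], improving on [KP], proved $L^1$ stability of Talagrand's inequality with the sharp exponent. Their result covers all uniformly log-concave reference measures, with a dimension-dependent constant.

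### 1.3 New results

For $0<\lambda<1$, define the Chernoff divergence to the translates of $\gamma_\beta$:
$$C^\beta_\lambda(v)=-\log\sup_{a\in\mathbb R^n}\int v^\lambda(\gamma_\beta^a)^{1-\lambda}\,dx,\qquad C_\lambda:=C^1_\lambda .$$
It is nonnegative, and it vanishes only on those translates. By Cauchy–Schwarz,
$$\inf_a\|v-\gamma_\beta^a\|_1^2\le 8\,C^\beta_{1/2}(v).$$
Unlike the $L^1$ and Hellinger distances, $C^\beta_\lambda$ is unbounded and is additive over products.

**Theorem 1.** *Let $(p,q)$ be a forward pair, $d=\frac1p-\frac1q$, and $\beta>0$.*

*(a) For every $n$ and every $v\in\mathcal K_\beta$,*
$$N_{p,q}(v)\le N_{p,q}(\gamma_\beta)\,\exp\big(-\theta\,C^\beta_{1/p}(v)\big),\qquad \theta=\frac d{1+d}.$$
*For $\beta\ge1$ one may take the larger value $\theta=1-e^{-d}$. For $\beta=1$ the inequality fails if $\theta>pd$.*

*(b) Define $r$ by $r'=q'+(p'-q')/\beta$, and let $k=r/p$. Then $N_{p,q}(v)\le N_{p,q}(\gamma_\beta)$ for every density with $\|v\|_{L^k(dx)}\le\|\gamma_\beta\|_{L^k(dx)}$. Every $v\in\mathcal K_\beta$ satisfies this condition.*

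For $\beta=1$, part (a) says that for all $f\ge0$, in every dimension,
$$\|P_sf\|_{L^q(\gamma)}\le\|f\|_{L^p(\gamma)}^{1-\theta}\Big(\sup_{b\in\mathbb R^n}\int f\,e^{b\cdot x-p'|b|^2/2}\,d\gamma\Big)^{\theta},\qquad\theta=1-e^{-d}.$$
The exponentials here have unit norm in $L^{p'}(\gamma)$. So if $\|f\|_p=1$ and $\|P_sf\|_q\ge\varepsilon$, then $f$ has correlation at least $\varepsilon^{1/\theta}$ with one of them. This is informative for small $\varepsilon$ as well as for $\varepsilon$ near $1$.

**Theorem 2.** *Let $(p,q)$ be a reverse pair, and let $\beta>0$ satisfy $\beta_s>0$. There is an explicit $c=c(p,q,\beta)>0$, independent of $n$, such that for all $v\in\mathcal K_\beta$,*
$$N_{p,q}(v)\ge N_{p,q}(\gamma_\beta)\exp\big(c\,C^\beta_{1/2}(v)\big).$$

Besides adding a remainder, Theorem 2 removes the restriction in [BNT] linking the sign of $pq$ to the sign of $\beta-1$.

**Theorem 3.** *Let $H(v)<\infty$, $\beta>0$ and $0<\lambda<1$.*

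*(a) If $(1-\beta)(J(v)-n/\beta)\ge0$, then $\delta(v)\ge\delta(\gamma_\beta)+C^\beta_\lambda(v)$.*

*(b) If $(\beta-1)(h(v)-h(\gamma_\beta))\ge0$, then $\delta_{\rm Tal}(v)\ge\delta_{\rm Tal}(\gamma_\beta)+\frac{\sqrt\beta}{7}C^\beta_\lambda(v)$.*

*Both hypotheses are void for $\beta=1$. Both hold if $v\in\mathcal K_\beta$, or if $\beta<1$ and $\operatorname{tr}\operatorname{cov}(v)\le n\beta$. For $\beta=1$, the coefficient $1$ of $C_\lambda$ in (a) is the largest that works for all $\lambda$.*

Part (b) answers the question on Talagrand's inequality in [BNT, §1.4], with a remainder. The version without remainder can also be read off from the dimensional Talagrand inequality of [BGG]. In Section 8 we answer the question of [BNT, §1.4] on hypercontractivity for semi-log-superharmonic inputs in the negative.

**Corollary 4.** *For real $u\in H^1(\gamma)$ with $\|u\|_{L^2(\gamma)}=1$,*
$$2\int|\nabla u|^2d\gamma-\int u^2\log u^2\,d\gamma\ \ge\ \frac13\inf_{c\in\mathbb R,\,b\in\mathbb R^n}\|u-ce^{b\cdot x}\|^2_{L^2(\gamma)}.$$
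*If $u\ge0$, the constant $\frac13$ can be replaced by $\frac12$.*

In the normalisation of [DEFFL, DoS], this gives $\pi/3\le Q<2\pi\log2$ in every dimension. I do not determine the optimal value of $Q$, of $\theta$, or of $c$.

### 1.4 Method

We minimise a deficit plus a relative entropy penalty. The second variation shows that the smoothed minimiser satisfies a Poincaré inequality, and the argument of Fathi, Indrei and Ledoux [FIL] then shows that the minimiser is close to a Gaussian.

The penalisation is inspired by the selection principle of Cicalese–Leonardi [CL] and by the entropy minimisation of Gowers–Green–Manners–Tao [GGMT]. Passing from entropy inequalities to maximal correlation goes back to Ahlswede–Gács [AG]. We also use Gross's differentiation [G] and Beckner's convolution form of $P_s$ [Be]. The theorems of [BNT] and [DEFFL] are not used.

## 2. Preliminaries

A density $\mu$ with $H(\mu)<\infty$ has finite second moment. Let $m$ be its mean, and put
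$$H_0(\mu)=D(\mu\|\gamma^m)=H(\mu)-\tfrac12|m|^2,\qquad \eta(\mu)=h(\mu)-h(\gamma).$$
Let $M(\mu)$ be the supremum of $\mathbb E\langle X,Z\rangle$ over couplings of $\mu$ and $\gamma$. Expanding the definitions gives
$$H_0=-\eta+\tfrac12(\operatorname{tr}\operatorname{cov}-n),\qquad\delta=\eta+\tfrac12(J-n),\qquad\delta_{\rm Tal}=M-n-\eta. \tag{2.1}$$

**The divergence $C_\lambda$.** The Gibbs inequality $\log\int e^\phi d\sigma\ge\int\phi\,d\rho-D(\rho\|\sigma)$ gives, for every $\rho$ with $H(\rho)<\infty$,
$$C_\lambda(v)\le\lambda D(\rho\|v)+(1-\lambda)H_0(\rho). \tag{2.2}$$
By Hölder's inequality, $\lambda\mapsto C_\lambda(v)$ is nonnegative and concave. Hence
$$C_\alpha\ge\min\Big(\frac\alpha\lambda,\frac{1-\alpha}{1-\lambda}\Big)C_\lambda\qquad(0<\alpha,\lambda<1). \tag{2.3}$$
Hölder's inequality also gives $|e^{-C_\lambda(v)}-e^{-C_\lambda(w)}|\le\|v-w\|_1^\lambda$, so $C_\lambda$ is continuous in $L^1$.

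**The Ornstein–Uhlenbeck flow.** Let $\mu_t$ be the law of $e^{-t}X+\sqrt{1-e^{-2t}}Z$, where $X\sim\mu$ and $Z\sim\gamma$ are independent. Put $K(\mu)=\int\|\nabla^2\log(\mu/\gamma)\|_{\rm HS}^2\,d\mu$. For $H(\mu)<\infty$ we use the classical de Bruijn and Bakry–Émery identities (see [BGL, Ch. 5]):
$$H(\mu_t)=\int_t^\infty I(\mu_u)\,du\quad(t\ge0),\qquad\delta(\mu_t)=\int_t^\infty K(\mu_u)\,du\quad(t>0). \tag{2.4}$$
No smoothness of $\mu$ is needed. For $t>0$, the derivatives of $\log\mu_t$ are polynomials in conditional moments of $Z$, and so have moments of all orders.

By (2.4), $\delta(\mu_t)$ is nonincreasing on $(0,\infty)$. It is at most $\delta(\mu)$, because $I(\mu_t)\le I(\mu)$ and $H(\mu_t)\to H(\mu)$ as $t\to0$.

Since $\frac d{dt}\big(e^{2t}H(\mu_t)\big)=-2e^{2t}\delta(\mu_t)$, the *averaged deficit* has two expressions:
$$\bar\delta_T(\mu):=\frac{H(\mu)-e^{2T}H(\mu_T)}{e^{2T}-1}=\frac{\int_0^Te^{2t}\delta(\mu_t)\,dt}{\int_0^Te^{2t}\,dt}. \tag{2.5}$$
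The mean of $\mu_T$ is $e^{-T}m$, so $H$ may be replaced by $H_0$ in (2.5). Monotonicity and Chebyshev's integral inequality give, for $\alpha\in\{0,1\}$,
$$\delta(\mu_T)\le\bar\delta_T(\mu)\le\frac{\int_0^Te^{\alpha t}\delta(\mu_t)\,dt}{\int_0^Te^{\alpha t}\,dt}\le\delta(\mu). \tag{2.6}$$

## 3. The key estimate

**Proposition 5.** *If $H(\mu)<\infty$, $T>0$ and $0<\lambda<1$, then*
$$C_\lambda(\mu)\le(2e^{2T}-1)\,\bar\delta_T(\mu). \tag{3.1}$$
*Consequently,*
$$C_\lambda(\mu)\le\delta(\mu). \tag{3.2}$$

*Proof.* Inequality (3.2) follows from (3.1) and (2.6) by letting $T\to0$. We prove (3.1).

**Step 1: reduction.** Let $\mu^{(j)}$ be $\min(\mu,j\gamma)$, normalised to have mass one. Then $\mu^{(j)}\to\mu$ in $L^1$ and $H(\mu^{(j)})\to H(\mu)$. By lower semicontinuity, $H(\mu_T)\le\liminf H(\mu^{(j)}_T)$. Hence $\limsup\bar\delta_T(\mu^{(j)})\le\bar\delta_T(\mu)$. We may therefore assume that $\mu\le B\gamma$ for some constant $B$.

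**Step 2: a penalised problem.** On the set of densities with $D(\rho\|\mu)<\infty$, consider
$$\mathcal F(\rho)=\bar\delta_T(\rho)+\lambda D(\rho\|\mu).$$
This is well defined because $H(\rho)\le D(\rho\|\mu)+\log B$. Since $\bar\delta_T\ge0$, a minimising sequence has bounded relative entropy with respect to $\mu$. A subsequence therefore converges weakly.

Relative entropy is weakly lower semicontinuous, and so is $\bar\delta_T$. Indeed, for each $u>0$, weak convergence of the initial measures implies pointwise convergence of the positive densities $\rho_u$ and of all their derivatives. By (2.4) and (2.5), $\bar\delta_T(\rho)$ is an integral of $K(\rho_u)$ against a nonnegative weight, so Fatou's lemma applies.

Thus $\mathcal F$ has a minimiser $\rho$, and
$$\mathcal F(\rho)\le\mathcal F(\mu)=\bar\delta_T(\mu). \tag{3.3}$$

**Step 3: a Poincaré inequality.** Put $\ell=1-\lambda$ and $\sigma^2=1-e^{-2T}$. Let $X\sim\rho$ and $Y=e^{-T}X+\sigma Z$, so that $Y\sim\rho_T$.

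Take a bounded $g$ with $\mathbb Eg(X)=0$, and set $\rho^\pm=(1\pm\varepsilon g)\rho$. Then $\rho_T^\pm=(1\pm\varepsilon\hat g)\rho_T$, where $\hat g(Y)=\mathbb E[g(X)\mid Y]$. Whenever $D(\rho\|\nu)<\infty$,
$$D(\rho^+\|\nu)+D(\rho^-\|\nu)-2D(\rho\|\nu)=\varepsilon^2\,\mathbb Eg(X)^2+O(\varepsilon^4).$$
The same expansion holds with $\rho_T,\hat g$ in place of $\rho,g$. Since $\mathcal F(\rho^+)+\mathcal F(\rho^-)\ge2\mathcal F(\rho)$, we obtain
$$\frac{\mathbb Eg(X)^2-e^{2T}\,\mathbb E\hat g(Y)^2}{e^{2T}-1}+\lambda\,\mathbb Eg(X)^2\ge0.$$
Equivalently, $\mathbb E\hat g(Y)^2\le(1-\ell\sigma^2)\,\mathbb Eg(X)^2$.

So the map $g\mapsto\hat g$ between the mean-zero $L^2$ spaces has squared norm at most $1-\ell\sigma^2$. Its adjoint has the same norm, which means
$$\operatorname{Var}\mathbb E[\psi(Y)\mid X]\le(1-\ell\sigma^2)\operatorname{Var}\psi(Y).$$
Now use the law of total variance, followed by the Gaussian Poincaré inequality in $Z$:
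$$\ell\sigma^2\operatorname{Var}\psi(Y)\le\mathbb E\operatorname{Var}(\psi(Y)\mid X)\le\sigma^2\,\mathbb E|\nabla\psi(Y)|^2.$$
Thus $\rho_T$ has Poincaré constant at most $1/\ell$. Poincaré constants are subadditive under independent sums. For $t\ge T$, the constant of $\rho_t$ is therefore at most
$$e^{-2(t-T)}/\ell+1-e^{-2(t-T)}\le1/\ell.$$

**Step 4: conclusion.** Let $m$ be the mean of $\rho$. The vector field $\nabla\log(\rho_t/\gamma)$ has $\rho_t$-mean $e^{-t}m$. As in [FIL], apply the Poincaré inequality to its components:
$$K(\rho_t)\ge\ell\big(I(\rho_t)-e^{-2t}|m|^2\big)\qquad(t\ge T).$$
Integrating over $[T,\infty)$ and using (2.4) and (2.6) gives
$$\ell H_0(\rho_T)\le\delta(\rho_T)\le\bar\delta_T(\rho).$$
By (2.5), written with $H_0$,
$$\ell H_0(\rho)=e^{2T}\ell H_0(\rho_T)+\ell(e^{2T}-1)\bar\delta_T(\rho)\le(2e^{2T}-1)\bar\delta_T(\rho).$$
Finally, (2.2) and (3.3) give
$$C_\lambda(\mu)\le\lambda D(\rho\|\mu)+\ell H_0(\rho)\le(2e^{2T}-1)\mathcal F(\rho)\le(2e^{2T}-1)\bar\delta_T(\mu).\qquad\square$$

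## 4. Arbitrary inputs: Theorems 1(a) and 2 for $\beta=1$

Completing the square in the kernel of $P_s$ gives, for every forward or reverse pair,
$$\gamma(x)^{1/q}P_s[(v/\gamma)^{1/p}](x)=c_{n,p,q}\int v(y)^{1/p}\exp\Big(-\frac{|\kappa x-y|^2}{2\tau_{p,q}}\Big)dy, \tag{4.1}$$
where $\kappa=pe^s/q$ and $\tau_{p,q}=p(p'-q')/q'$. The number $\tau_{p,q}$ is negative when $pq<0$; the identity still holds in $[0,\infty]$. In particular, translating $v$ by $a$ translates (4.1) by $a/\kappa$ and leaves $N_{p,q}(v)$ unchanged.

**Reductions.** If $0<p<1$, Borell's inequality and the semigroup property allow us to replace $q$ by $\max(q,p/2)$. We therefore assume $pq>0$ throughout this section.

Write $f=(v/\gamma)^{1/p}$. We may assume that $f$ is bounded above and below by positive constants. To see this, let $f_j=\min(\max(f,1/j),j)$. Then $f_j^p\gamma\to v$ in $L^1$, and $P_sf_j\to P_sf$ pointwise. If $q>1$ or $q<0$, Fatou's lemma passes the desired inequality to the limit. If $0<q<1$ and $N_{p,q}(v)<\infty$, use dominated convergence with $f_j\le f+1$.

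For $0\le t\le s$, put
$$q_t=1+(p-1)e^{2t},\quad z=\frac1{q_t},\quad N_t=\|P_tf\|_{L^{q_t}(\gamma)},\quad v^{(t)}=\Big(\frac{P_tf}{N_t}\Big)^{q_t}\gamma.$$
Then $N_0=1$ and $\dot z=2z(z-1)$. Gross's differentiation formula is
$$\frac d{dt}\log N_t=\frac{2(q_t-1)}{q_t^2}\Big(H(v^{(t)})-\tfrac12I(v^{(t)})\Big).$$
In terms of $z$, it reads
$$\frac{d\log N_t}{dz}=\delta(v^{(t)}). \tag{4.2}$$

**Case $p>1$.** With $\tilde b=e^{-t}b$, we have
$$P_t\big[e^{b\cdot x-q_t'|b|^2/2}\big]=e^{\tilde b\cdot x-p'|\tilde b|^2/2}.$$
By the symmetry of $P_t$, the quantity
$$\sup_b\int P_tf\;e^{b\cdot x-q_t'|b|^2/2}\,d\gamma=N_t\,e^{-C_z(v^{(t)})}$$
does not depend on $t$. Hence
$$y:=\log N_t+C_{1/p}(v)=C_z(v^{(t)}).$$
By (4.2) and (3.2), $dy/dz\ge y$ on $(1/q,1/p)$. Thus $y(1/q)\le e^{-d}y(1/p)$, which says
$$\log N_{p,q}(v)\le-(1-e^{-d})\,C_{1/p}(v). \tag{4.3}$$

**Case $q<p<0$.** Put $y=\frac2{|p|}C_{1/2}(v)-\log N_t$. Let $\tilde q=1+(\frac p2-1)e^{2t}$ and $\lambda=\tilde q/q_t\in[\frac12,1)$. By Borell's inequality,
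$$\|P_tf\|_{\tilde q}\ge\|f\|_{p/2}=\Big(\int\sqrt{v\gamma}\Big)^{2/p}\ge e^{2C_{1/2}(v)/|p|}.$$
Therefore
$$\int(v^{(t)})^\lambda\gamma^{1-\lambda}=\big(\|P_tf\|_{\tilde q}/N_t\big)^{\tilde q}\le e^{-|\tilde q|y}.$$
This argument does not use the bounds on $f$, so it applies to every translate of $v$. By (4.1), it follows that $C_\lambda(v^{(t)})\ge|\tilde q|y$.

Together with (3.2) and $\delta\ge0$, this gives $\delta(v^{(t)})\ge|q_t|y/2$. By (4.2), $dy/dz\le y/(2z)$. So $|z|^{-1/2}y$ is nonincreasing as $z$ increases from $1/p$ to $1/q$, and
$$\log N_{p,q}(v)\ge\frac2{|p|}\big(1-\sqrt{p/q}\big)C_{1/2}(v)\ge\Big|\frac1p-\frac1q\Big|\,C_{1/2}(v).$$

**Case $0<q<p<1$.** Define a time change by $u(0)=0$ and $\dot u=2z-1\ge1$. Let $\nu=v_{u(t)}$ be the Ornstein–Uhlenbeck flow of $v$ at time $u(t)$. Put $\phi=\log P_tf$, $G=\nabla\log(\nu/\gamma)$, and
$$\Lambda(t)=\int\phi\,d\nu-zH(\nu).$$
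Then $\Lambda(0)=0$, and $\Lambda(s)\le\log N_{p,q}(v)$ by the Gibbs inequality.

We have $\partial_t\phi=(\Delta-x\cdot\nabla)\phi+|\nabla\phi|^2$. Integration by parts gives
$$\begin{aligned}\Lambda'&=\int\big(|\nabla\phi|^2-2z\nabla\phi\cdot G\big)d\nu+z(2z-1)I(\nu)-2z(z-1)H(\nu)\\&=\int|\nabla\phi-zG|^2d\nu+2z(z-1)\delta(\nu)\\&\ge\Big(\frac1p-1\Big)\dot u\,\delta(v_{u(t)}).\end{aligned}$$
Since $u(s)\ge s$, inequalities (2.6) and (3.1) yield
$$\log N_{p,q}(v)\ge\Big(\frac1p-1\Big)\int_0^s\delta(v_u)\,du\ge\Big(\frac1p-1\Big)\frac{s}{2e^{2s}-1}\,C_{1/2}(v).$$

This proves the inequalities of Theorems 1(a) and 2 for $\beta=1$.

## 5. Two lemmas for $\beta\ne1$

For a density $w=\Phi\gamma$ and $k>0$, define
$$E_k(w)=\frac{\|w\|_{L^k(dx)}}{\|\gamma\|_{L^k(dx)}}=\Big(\int\Phi(x/\sqrt k)^k\,d\gamma\Big)^{1/k}.$$
When this is finite, define the density
$$w^{[k]}(x)=E_k(w)^{-k}\,\Phi(x/\sqrt k)^k\,\gamma(x).$$
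It is the normalisation of $w(x/\sqrt k)^k$. Translating $w$ by $a$ leaves $E_k(w)$ unchanged and translates $w^{[k]}$ by $\sqrt k\,a$.

The first lemma converts a change of variance into a change of exponent.

**Lemma 6.** *Let $(p,q)$ be a forward or reverse pair, and let $\beta\ne1$ satisfy $\beta_s>0$. Define $r'=q'+(p'-q')/\beta$ and $k=r/p$. Then $(r,q)$ is a pair of the same type, and $k>0$. The sign of $k-1$ is that of $\beta-1$ if $p>1$ or $p<0$, and is the opposite sign if $0<p<1$.*

*If $w(x)=\beta^{n/2}v(\sqrt\beta x)$ and $E_k(w)<\infty$, then*
$$N_{p,q}(v)=N_{p,q}(\gamma_\beta)\;E_k(w)^{1/p}\;N_{r,q}(w^{[k]}). \tag{5.1}$$

*Proof.* For a forward pair, $r'>q'>1$, so $1<r<q$. Also $r>p$ exactly when $\beta>1$.

For a reverse pair, $p'<q'<1$. Hence $r'<q'$, and so $q<r<1$. Here $r<p$ exactly when $\beta>1$. Since $r'=p'\beta_s/\beta$, the numbers $r$ and $p$ have the same sign. The assertions about $k$ follow.

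For a constant $c_0$ independent of $v$,
$$v(y)^{1/p}=c_0\,E_k(w)^{1/p}\,w^{[k]}\big(\sqrt{k/\beta}\,y\big)^{1/r}.$$
Moreover, $\tau_{p,q}\,k/\beta=\tau_{r,q}$. Substitute these in (4.1), change variables, and take $L^q(dx)$ norms. This gives (5.1) up to a factor independent of $v$. Taking $v=\gamma_\beta$ identifies the factor. $\square$

Let $\mathcal S$ be the class of densities $w=\Phi\gamma$ with finite second moment and $\log\Phi$ subharmonic. Let $\mathcal L$ be the class with $\log\Phi$ concave. These are the rescaled versions of $\mathcal K_\beta$ for $\beta>1$ and $\beta<1$ respectively. Both are translation invariant.

The sign of $\log E_k$ on these classes is known from majorisation results [DPS, MeR]. We need a quantitative version, which we prove directly.

**Lemma 7.** *Fix $0<\lambda<1$, and put $y(k)=C_\lambda(w)+\lambda\log E_k(w)$.*

1. *If $w\in\mathcal S$ and $k\ge1$, then $y(k)\le k^{-\lambda}C_\lambda(w)$.*
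2. *If $w\in\mathcal L$ and $k\le1$, then $y(k)\le k^{\lambda/(1-\lambda)}C_\lambda(w)$.*
3. *In both of these cases, $E_k(w)\le1$ and $C_\lambda(w^{[k]})\ge k\,y(k)$.*
4. *If $w\in\mathcal S$ and $k<1$, then $\log E_k(w)\ge\frac{1-k}{2-k}C_\lambda(w)$.*
5. *If $w\in\mathcal L$ and $k>1$, then $\log E_k(w)\ge(1-\frac1k)C_\lambda(w)$.*

*Proof.* Let $X\sim w$ and $Z\sim\gamma$ be independent.

**Entropy bounds.** Suppose $w\in\mathcal S$. Then $\Phi$ is subharmonic, so $\Phi(0)\le\int\Phi\,d\gamma=1$. Applying this to all translates gives $w\le(2\pi)^{-n/2}$. In particular $H(w)<\infty$, and $w^{[k]}\in\mathcal S$ for $k\ge1$.

By the sub-mean value property,
$$\mathbb E\log\Phi(X+\sqrt tZ)\ge\mathbb E\log\Phi(X)=H(w). \tag{5.2}$$
Hence
$$h(X+\sqrt tZ)\le-\mathbb E\log w(X+\sqrt tZ)\le h(w)+nt/2.$$
By de Bruijn's identity, $\int_0^tJ(X+\sqrt uZ)\,du\le nt$. Lower semicontinuity of $J$ then gives $J(w)\le n$. Using (2.1) and (3.2), we conclude that
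$$J(w)\le n,\qquad\eta(w)\ge\delta(w)\ge C_\lambda(w)\qquad(w\in\mathcal S). \tag{5.3}$$

Suppose instead $w\in\mathcal L$. Then $w^{[k]}\in\mathcal L$ for all $k>0$. The Brascamp–Lieb variance inequality [BL] gives $\operatorname{cov}(w)\le\mathrm{id}$. By (2.1), and (2.2) with $\rho=w$,
$$-\eta(w)\ge H_0(w)\ge\frac{C_\lambda(w)}{1-\lambda}\qquad(w\in\mathcal L). \tag{5.4}$$

**Part 3.** Put $z=1/k$. Differentiation under the integral gives
$$\frac d{dz}\log E_k(w)=\eta(w^{[k]}). \tag{5.5}$$
This is valid for $k>1$ on $\mathcal S$, and for all $k>0$ on $\mathcal L$. In both cases $E_k$ is continuous up to $k=1$, where it equals $1$. By (5.3) and (5.4), $E_k\le1$ in the two stated cases.

Apply this conclusion to the normalisation of $\Phi^\lambda\gamma$, which lies in the same class as $w$. It gives
$$\int(w^{[k]})^\lambda\gamma^{1-\lambda}=E_k(w)^{-k\lambda}\int\Phi(x/\sqrt k)^{k\lambda}d\gamma\le E_k(w)^{-k\lambda}\Big(\int\Phi^\lambda d\gamma\Big)^k\le e^{-ky(k)}.$$
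The same bound holds for every translate of $w$, which proves part 3.

**Parts 1 and 2.** Combine (5.5), the bounds (5.3) and (5.4) for $w^{[k]}$, and part 3.

On $\mathcal S$ we get $dy/dz\ge\lambda y/z$ for $z<1$, so $z^{-\lambda}y$ is nondecreasing in $z$.

On $\mathcal L$ we get $dy/dz\le-\frac\lambda{1-\lambda}\,y/z$ for $z>1$, so $z^{\lambda/(1-\lambda)}y$ is nonincreasing in $z$.

Both claims follow because $y=C_\lambda(w)$ at $z=1$.

**Part 4.** Write $k=e^{-2T}$. If $Y\sim w_T$, then $Y/\sqrt k$ has the law of $X+\sqrt{1/k-1}\,Z$. The Gibbs inequality and (5.2) give
$$\log E_k(w)\ge\mathbb E\log\Phi(Y/\sqrt k)-\tfrac1kH(w_T)\ge H(w)-e^{2T}H(w_T)=\big(\tfrac1k-1\big)\bar\delta_T(w).$$
Now apply (3.1).

**Part 5.** Translate $w$ so that $\mathbb EX=0$. By Jensen's inequality, $\log\Phi(0)\ge\mathbb E\log\Phi(X)=H(w)$. Concavity on the segment from $0$ to $X$ then gives $\mathbb E\log\Phi(X/\sqrt k)\ge H(w)$. By the Gibbs inequality,
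$$\log E_k(w)\ge\mathbb E\log\Phi(X/\sqrt k)-\tfrac1kH(w)\ge\big(1-\tfrac1k\big)H_0(w).$$
Now apply (5.4). $\square$

## 6. Proof of Theorems 1 and 2 for $\beta\ne1$

Let $r,k,w$ be as in Lemma 6. Scaling shows that $C^\beta_\lambda(v)=C_\lambda(w)$ and $E_k(w)=\|v\|_k/\|\gamma_\beta\|_k$.

**Theorem 1(b).** The inequality follows from (5.1) and Nelson's inequality for $(r,q)$. The last assertion is Lemma 7(3). (For $\beta=1$ we have $k=1$, and the statement is Nelson's inequality.)

**Theorem 1(a).** Use Lemma 7 with $\lambda=1/p$. Write $C=C_{1/p}(w)$ and $\theta_r=1-e^{-(1/r-1/q)}$. By (5.1), and (4.3) for the pair $(r,q)$,
$$R:=\log\frac{N_{p,q}(v)}{N_{p,q}(\gamma_\beta)}+C\ \le\ y(k)-\theta_r\,C_{1/r}(w^{[k]}).$$
We must show that $R\le(1-\theta)C$.

*Let $\beta>1$*, so that $k>1$. By (2.3) and Lemma 7(3),
$$C_{1/r}(w^{[k]})\ge k^{-1}C_{1/p}(w^{[k]})\ge y(k).$$
Lemma 7(1) then gives $R\le(1-\theta_r)k^{-1/p}C$. Since $\log k\ge1-1/k$, we have $k^{-1/p}\le e^{-(1/p-1/r)}$. Hence
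$$R\le e^{-d}C\le\frac{C}{1+d}.$$

*Let $\beta<1$*, so that $1<r<p$. Put $\omega=(r-1)/(p-1)\in(0,1)$ and $\theta=d/(1+d)$. Note that $\theta\le\theta_r$. By (2.3) and Lemma 7(3),
$$C_{1/r}(w^{[k]})\ge\frac{p'}{r'}\,k\,y(k)=\omega\,y(k).$$
Lemma 7(2) then gives
$$R\le(1-\theta\omega)\,k^{1/(p-1)}\,C.$$
We bound the two factors separately. First,
$$1-\theta\omega=(1-\theta)\big(1+d(1-\omega)\big)\le(1-\theta)e^{d(1-\omega)}.$$
Second, $k=1-(1-\omega)(p-1)/p$, so $k^{1/(p-1)}\le e^{-(1-\omega)/p}$. Since $d\le1/p$, we conclude that $R\le(1-\theta)C$.

The assertion about $\theta>pd$ is proved in Section 8. $\square$

**Theorem 2.** By (5.1) and Borell's inequality for $(r,q)$,
$$\log\frac{N_{p,q}(v)}{N_{p,q}(\gamma_\beta)}\ge\frac1p\log E_k(w).$$
The value $E_k(w)=\infty$ can occur only when $p>0$ and $\beta>1$. The inequality remains true in that case, by restricting $v$ to large balls and using monotonicity.

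Lemma 7 with $\lambda=\frac12$ now gives the theorem, with the following values of $c$.

| | $\beta>1$ | $\beta<1$ |
|---|---|---|
| $p<0$ | $-\frac2p(1-k^{-1/2})$, by part 1 | $-\frac2p(1-k)$, by part 2 |
| $0<p<1$ | $\frac{1-k}{p(2-k)}$, by part 4 | $\frac1p(1-\frac1k)$, by part 5 |

All four are positive by Lemma 6. $\square$

## 7. Proof of Theorem 3 and Corollary 4

**Theorem 3 for $\beta=1$.** Part (a) is (3.2).

For part (b), use the Otto–Villani estimate $W_2(v,\gamma)\le\int_0^\infty\sqrt{I(v_t)}\,dt$ from [OV]. By Cauchy–Schwarz,
$$W_2(v,\gamma)^2\le\int_0^\infty e^tI(v_t)\,dt.$$
Integrating by parts, using (2.4) and $H(v_t)\le e^{-2t}H(v)$, gives
$$\int_0^\infty e^tI(v_t)\,dt=H(v)+\int_0^\infty e^tH(v_t)\,dt.$$
Hence, by (2.6) and (3.1),
$$\delta_{\rm Tal}(v)\ge\int_0^\infty e^t\delta(v_t)\,dt\ge(e^T-1)\bar\delta_T(v)\ge\frac{e^T-1}{2e^{2T}-1}\,C_\lambda(v).$$
Taking $e^T=2$ gives the constant $1/7$.

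**General $\beta$.** Let $w(x)=\beta^{n/2}v(\sqrt\beta x)$. Then $J(w)=\beta J(v)$, $M(w)=M(v)/\sqrt\beta$ and $\eta(w)=h(v)-h(\gamma_\beta)$. In part (a) we may assume $J(v)<\infty$. By (2.1),
$$\delta(v)-\delta(\gamma_\beta)=\delta(w)+\frac{1-\beta}2\Big(J(v)-\frac n\beta\Big),$$
$$\delta_{\rm Tal}(v)-\delta_{\rm Tal}(\gamma_\beta)=\sqrt\beta\,\delta_{\rm Tal}(w)+(\sqrt\beta-1)\big(h(v)-h(\gamma_\beta)\big).$$
Both inequalities follow by applying the case $\beta=1$ to $w$.

It remains to check the sufficient conditions. For $\beta>1$ and $v\in\mathcal K_\beta$, both hypotheses follow from (5.3). If $\beta<1$ and $\operatorname{tr}\operatorname{cov}(v)\le n\beta$, then $J(v)\ge n/\beta$ by the Cramér–Rao inequality, and $h(v)\le h(\gamma_\beta)$ by the maximum entropy property of Gaussians. This includes $\mathcal K_\beta$ for $\beta<1$, by [BL]. Optimality of the coefficient is proved in Section 8. $\square$

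**Corollary 4.** The left side equals $\delta(u^2\gamma)$. Let $\operatorname{dist}(u)$ be the $L^2(\gamma)$ distance from $u$ to the functions $ce^{b\cdot x}$. If $u\ge0$, then by (3.2),
$$\operatorname{dist}(u)^2=1-e^{-2C_{1/2}(u^2\gamma)}\le2\delta(u^2\gamma).$$

In general, after a change of sign, assume $m=\|u_-\|_2^2\le\frac12$. Let $\delta_\pm$ be the deficits of the normalised functions $u_\pm$. Then
$$\delta(u^2\gamma)=(1-m)\delta_++m\delta_--m\log m-(1-m)\log(1-m)\ge(1-m)\delta_++m.$$
By the triangle and Cauchy–Schwarz inequalities,
$$\operatorname{dist}(u)\le\sqrt{2(1-m)\delta_+}+\sqrt m\le\sqrt{3\,\delta(u^2\gamma)}.\qquad\square$$

## 8. Two examples

**Size of the constants.** Let $v=\frac12(\gamma^b+\gamma^{-b})$, and let $|b|\to\infty$. We have
$$\int v^\lambda(\gamma^a)^{1-\lambda}\le2^{-\lambda}\sum_\pm e^{-\lambda(1-\lambda)|a\pm b|^2/2},$$
so $\liminf C_\lambda(v)\ge\lambda\log2$.

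Convexity gives $I(v)\le|b|^2$, and $v\ge\frac12\gamma^{\pm b}$ gives $H(v)\ge\frac12|b|^2-\log2$. Thus $\delta(v)\le\log2$. An inequality $\delta\ge A\,C_\lambda$ therefore forces $A\le1/\lambda$. Letting $\lambda\to1$ proves the optimality claim in Theorem 3.

Next, use $v\ge\frac12\gamma^{\pm b}$ in (4.1). The $q$-th power of (4.1) is at least $2^{-q/p}\max(\gamma^{b/\kappa},\gamma^{-b/\kappa})$, so $\liminf N_{p,q}(v)\ge2^{-d}$. Theorem 1(a) with $\beta=1$ therefore forces $\theta\le pd$. In particular, our $\theta$ is within a factor $p(1+d)$ of the optimum for $\beta=1$.

**Semi-log-superharmonicity is not enough.** Bez, Nakamura and Tsuji asked whether their forward inequality for $\beta<1$ holds under the weaker assumption $\Delta\log v\le-n/\beta$. It does not, for any forward pair and any $\beta<1$.

Let $v$ be the centred Gaussian with covariance $\operatorname{diag}(b,1,\dots,1)$, where $1/b=n/\beta-(n-1)$. Then $\Delta\log v=-n/\beta$ and $\beta/n\le b<1$. Since $N_{p,q}$ is multiplicative over products,
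$$N_{p,q}(v)=b^{\frac1{2p'}}\Big(1+(b-1)\frac{q'}{p'}\Big)^{-\frac1{2q'}}\ge\Big(\frac\beta n\Big)^{\frac1{2p'}}.$$
On the other hand, $N_{p,q}(\gamma_\beta)$ decays exponentially in $n$. Hence $N_{p,q}(v)>N_{p,q}(\gamma_\beta)$ for all large $n$. When $\frac12<\beta<1$, this $v$ also satisfies the integrability hypothesis $v\in L^2(\gamma_\beta^{-1})$ of [BNT].
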